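\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[A polynomial bound for the harmonic algorithm]{Memoryless servers\\ or A polynomial bound for the harmonic\\ $k$-server algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{68W27, 68W20, 05C81, 60J27}
\keywords{Online algorithms, $k$-server problem, harmonic algorithm, random spanning forests, Green kernel, multiresolution.}

\begin{abstract}
The harmonic algorithm for the $k$-server problem answers a request by moving one server, chosen with probability inversely proportional to its distance from the request. We prove that it is $20(k+1)^{50}$-competitive on every metric space, against adaptive online adversaries. This improves the bound $O(2^k\log k)$ of Bartal and Grove, and shows that a memoryless algorithm can have a polynomial competitive ratio on all metric spaces. The proof uses a multiresolution potential. Its scales can be described by the mean size of a tree in a random spanning forest, and its values by the Green kernel of that forest. The exact ratio $k(k+1)/2$ conjectured by Raghavan and Snir is not reached.
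\end{abstract}

\maketitle

\section{Introduction}
In the $k$-server problem \cite{MMS}, $k$ servers occupy points of a metric space $(\XX,d)$. Requests arrive one at a time, and a server has to be sent to each of them before the next one is revealed. The cost is the total distance travelled. An algorithm is \emph{memoryless} if its decisions depend only on the current request and on the current positions of its servers. The best known example is the \emph{harmonic algorithm} of Raghavan and Snir \cite{RS}. If the requested point $a$ holds a server, it does nothing. Otherwise it sends the server $s$ with probability
\[
\frac{1/d(s,a)}{\sum_{s'}1/d(s',a)} .
\]
Its competitive ratio on general metric spaces is at least $k(k+1)/2$, and this value was conjectured to be exact in 1989 \cite{RS}. The upper bounds of \cite{Gr,BG} are exponential in $k$. This paper decides between polynomial and exponential growth. We first recall the case which is well understood.

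\subsection{The harmonic algorithm with one hole.}
The algorithm is compared with an adversary, who chooses the requests and serves them with $k$ servers of her own. Call \emph{hole} a point which holds one of her servers and none of the algorithm's. Suppose that the two configurations differ only by one hole $a$ and one spare server $z$, and that she keeps requesting the current hole. The hole then performs a random walk on $k+1$ points, with conductances $1/d$, until it reaches $z$. Using Kirchhoff's forest formulas, Bartal, Chrobak, Noga and Raghavan \cite{BCNR} showed that the mean cost of this walk is at most $\frac12k(k+1)\,d(a,z)$. This proves the conjectured bound against \emph{lazy} adversaries, who move only when there is no hole.

\subsection{General adversaries.}
We consider \emph{adaptive online} adversaries \cite{BBKTW}. In each round the adversary sees all previous moves, chooses a request, and moves her servers so that one of them is on the request. The algorithm then answers. This includes the case of a fixed sequence of requests, served optimally offline.

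There may now be many holes. The network on which one of them walks is changed by the moves of the others, so the formulas for a fixed network no longer apply. A natural substitute is a potential which matches the two configurations and puts a price on each matched pair. Three questions arise.
\begin{description}
\item[(Q1)] Which scales should be used around a server, in a space with no dimension and no natural hierarchy?
\item[(Q2)] The rate at which a hole attracts servers depends on all their positions. How can prices reflect this, when every move then changes the prices of the other pairs?
\item[(Q3)] How can the scales be added up without exponential weights?
\end{description}

\subsection{Our approach for scales, prices and weights.}
Avena, Castell, Gaudilli\`ere and M\'elot \cite{ACGM} met the analogue of (Q1) when they built a multiresolution analysis on an arbitrary weighted graph. They take as scale the parameter $q$ of a random rooted spanning forest, and tune it through the mean number of roots. Local means are the rows of a Green kernel $K_q$, and coarse networks are Schur complements. The quantities below can be described in similar terms on a star-shaped network around each server.

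Let $S$ and $A$ be the configurations of the algorithm and of the adversary. For $z,p\in\XX$ and $t>0$, set
\begin{equation}\label{def.kappa}
\kappa_{z,t}(p)=\frac{t}{\max(t,d(z,p))},
\end{equation}
\begin{equation}\label{def.mn}
m_z(t)=1+\sum_{b\in A}\kappa_{z,t}(b),\qquad
n_z(t)=m_z(t)+\sum_{s\in S}\kappa_{z,t}(s),\qquad
G_z(t)=\frac{t}{n_z(t)} .
\end{equation}
As shown in Section \ref{forest.sec}, $m_z(t)$ and $n_z(t)$ are mean tree sizes in forests with parameter $q=1/t$, and $G_z(t)$ is a diagonal value of the Green function.

To answer (Q1), we index the scales by a \emph{level} $\xi\ge1$. The \emph{scale} and the \emph{cap} of $z$ at level $\xi$ are
\begin{equation}\label{def.tau}
\tau_z(\xi)=\inf\{t>0:\ m_z(t)\ge\xi\},\qquad h_z(\xi)=G_z(\tau_z(\xi)),
\end{equation}
with $\inf\emptyset=\infty$, $G_z(0)=0$ and $G_z(\infty)=\infty$. The scales depend only on the adversary's configuration.

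To answer (Q2), we let the price of a pair at level $\xi$ be
\begin{equation}\label{def.c}
c_\xi(z,b)=\min\Big(\frac{8\,d(z,b)}{\xi},\ h_z(\xi)\Big).
\end{equation}
The cap of a server may increase when another server moves. The main observation is that, for the harmonic probabilities, the mean increase is at most the cap times the probability that the server itself moves. In that event its price drops to zero.

To answer (Q3), we draw $\xi$ from the density $48\,\xi^{-49}$ on $[1,\infty)$. Writing $\E$ for the expectation over $\xi$, we set
\begin{equation}\label{def.Phi}
\Phi(S,A)=\min_{\pi}\ \sum_{s\in S}\E\big[c_\xi(s,\pi(s))\big],
\end{equation}
where $\pi$ ranges over the bijections from $S$ to $A$. A power law is enough because the gains and losses at a level depend on ratios of tree sizes.

\subsection{Description of the results.}
Let $W(S,A)=\min_\pi\sum_{s\in S}d(s,\pi(s))$, and let $\mathbf E$ denote the expectation over the random choices made during the game.

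\begin{theo}[Competitive ratio]\label{main.theo}
Let $(\XX,d)$ be any metric space and $k\ge1$. Let the harmonic algorithm start from $S_0$, and an adaptive online adversary from $A_0$. After any fixed number of rounds, their costs satisfy
\[
\mathbf E[\mathrm{cost}_{\mathrm{harmonic}}]\le 20(k+1)^{50}\,\Big(\mathbf E[\mathrm{cost}_{\mathrm{adversary}}]+W(S_0,A_0)\Big).
\]
\end{theo}

With the lower bound of \cite{RS}, the worst-case competitive ratio of the harmonic algorithm is therefore $k^{\Theta(1)}$. In particular, a polynomial ratio can be achieved on all metric spaces with no memory and with $k$ distance evaluations per request.

The theorem follows from two properties of $\Phi$.

\medskip\noindent{\bf Moves of the adversary} (Proposition \ref{lip.prop}).
{\it If she moves one server by a distance $\delta$, then $\Phi$ increases by at most $(k+7)\delta$.}

\medskip\noindent{\bf Moves of the algorithm} (Proposition \ref{drift.prop}).
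{\it When the algorithm serves a point of $A$, the mean decrease of $\Phi$ is at least its mean cost divided by $10k(k+1)^{48}$.}

\subsection{Related works.}
We refer to \cite{BE,Ko} for surveys. The work function algorithm has a ratio linear in $k$ \cite{KP}, but it keeps track of the optimal offline costs of the past requests. Coppersmith, Doyle, Raghavan and Snir \cite{CDRS} gave a $k$-competitive memoryless algorithm, different from the harmonic one, for metrics which are effective resistances of networks.

The harmonic algorithm is $3$-competitive for two servers \cite{CL}. Berman, Karloff and Tardos \cite{BKT} proved that it is competitive for three servers. Grove \cite{Gr} did so for all $k$, with ratio $O(k2^k)$, and Bartal and Grove \cite{BG} obtained $O(2^k\log k)$. To our knowledge this was the best bound for any memoryless algorithm on general metric spaces. The polynomial bounds for the harmonic algorithm in \cite{RS,BCNR} restrict the adversary.

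Several of our ingredients are not new. Potentials built on a matching between the two configurations are classical, and are used in \cite{CDRS,Gr,BG}. Local radii defined by prescribing a smoothed mass are used in facility location \cite{MP}. The forest measure and its relation with the Green kernel come from \cite{Wi,AG}, and the same measure is used for a multiresolution in \cite{ACGM}. We do not use the intertwining relation of \cite{ACGM}. What we add is the capped price \eqref{def.c}, the inequality of Proposition \ref{green.prop}, and the summation over levels.

\subsection{Organization of the paper}
Section \ref{notation.sec} fixes notations and recalls the potential method. Section \ref{forest.sec} describes the forests and the properties of the caps. Section \ref{potential.sec} estimates the variation of $\Phi$ level by level. Section \ref{sum.sec} sums these estimates and concludes. No external result is needed for the proof of Theorem \ref{main.theo}.

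\section{Notations and preliminary results.}\label{notation.sec}

\subsection{Configurations and levels.}
A configuration is a family of $k$ labelled points, which may coincide. Sums and bijections always refer to the labels, and a server and its position are denoted by the same letter.

Let $a$ be a point which holds no server of $S$. For $s\in S$ we write $e_s=d(s,a)>0$, and $S^s$ for the configuration obtained by moving $s$ to $a$. We set
\[
\LL_aF(S,A)=\sum_{s\in S}\frac{F(S^s,A)-F(S,A)}{e_s}.
\]
We write $u_+=\max(u,0)$, and $\E[Y;B]$ for the expectation of $Y$ restricted to the event $B$. The law of the level satisfies, for $u\ge1$,
\begin{equation}\label{level.eq}
\P(\xi>u)=u^{-48},\qquad \E\Big[\frac u\xi\,;\ \xi>u\Big]=\frac{48}{49}\,u^{-48}.
\end{equation}

\subsection{The potential method.}
The following reduction is standard.

\begin{lem}\label{potential.lem}
Let $F\ge0$ be a function of two configurations, and let $M,\varepsilon>0$. Assume that moving one point of $A$ by a distance $\delta$ increases $F(S,A)$ by at most $M\delta$. Assume also that $\LL_aF(S,A)\le-\varepsilon$ whenever $a\in A$ holds no server of $S$. Then
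\[
\mathbf E[\mathrm{cost}_{\mathrm{harmonic}}]\le\frac k\varepsilon\Big(M\,\mathbf E[\mathrm{cost}_{\mathrm{adversary}}]+F(S_0,A_0)\Big).
\]
\end{lem}

\begin{proof}
By conditioning on her own random choices, we may assume that the adversary is deterministic. There are then finitely many possible histories.

Condition on the history up to her move in a given round, so that the request $a$ belongs to $A$. If $a$ holds a server of $S$, the algorithm pays nothing and leaves $F$ unchanged. Otherwise let $w=\sum_s1/e_s$. The mean cost of the algorithm is $k/w$, and the mean variation of $F$ is $\LL_aF/w\le-\varepsilon/w$. Hence the quantity
\[
\mathrm{cost}_{\mathrm{harmonic}}+\frac k\varepsilon\big(F-M\,\mathrm{cost}_{\mathrm{adversary}}\big)
\]
does not increase in mean when the algorithm moves. It does not increase when the adversary moves either. We conclude with $F\ge0$.
\end{proof}

\section{Random spanning forests, scales and caps.}\label{forest.sec}

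\subsection{A random forest on a star.}
Consider a finite graph with symmetric conductances $w$, and let $L$ be the generator of the walk with jump rates $w$. The random forest with parameter $q>0$ gives each rooted spanning forest $\phi$ a probability proportional to $q^{\#\mathrm{roots}(\phi)}\prod_{e\in\phi}w(e)$. Its roots form a determinantal process with kernel $K_q=q(q\,\Id-L)^{-1}$; see \cite{AG}.

Fix $z\in\XX$ and $t>0$. We use the star with a centre $o$ and with one leaf for each of the $2k$ points of $S$ and $A$. The leaf $p$ is joined to $o$ by the conductance $w_p=1/(d(z,p)-t)_+$, an infinite conductance being understood as a limit. Thus $o$ stands for the ball of radius $t$ around $z$.

\begin{prop}[Green kernel of the star]\label{star.prop}
For $q=1/t$,
\[
(q\,\Id-L)^{-1}(o,o)=G_z(t),\qquad K_q(o,o)=\frac1{n_z(t)},\qquad K_q(o,p)=\frac{\kappa_{z,t}(p)}{n_z(t)} .
\]
Given that $o$ is a root, its tree has mean size $n_z(t)$. On the star formed by the points of $A$ alone, this mean size is $m_z(t)$.
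\end{prop}

\begin{proof}
We have $w_p/(q+w_p)=\kappa_{z,t}(p)$. The Schur complement of the leaves in $q\,\Id-L$ is therefore
\[
q+\sum_p\Big(w_p-\frac{w_p^2}{q+w_p}\Big)=q\,n_z(t),
\]
which gives the first two formulas. The third follows from $(q+w_p)K_q(o,p)=w_pK_q(o,o)$. If $o$ is a root, each leaf independently is attached to $o$, with weight $w_p$, or is a root, with weight $q$. This gives the mean sizes.
\end{proof}

We denote the corresponding local mean by $\nu_{z,t}(p)=\kappa_{z,t}(p)/n_z(t)$. It satisfies
\begin{equation}\label{nu.eq}
\nu_{z,t}(p)=\frac{G_z(t)}{\max(t,d(z,p))},\qquad \sum_{s\in S}\nu_{z,t}(s)\le1 .
\end{equation}

\subsection{Properties of the scales.}
The functions $\kappa_{z,t}(p)$, $m_z(t)$ and $n_z(t)$ are continuous and nondecreasing in $t$. So is $G_z(t)$, since $1/G_z(t)=1/t+\sum_p1/\max(t,d(z,p))$. Hence $\tau_z(\xi)$ and $h_z(\xi)$ are nondecreasing in $\xi$. Both are infinite exactly when $\xi>k+1$, whatever $z$, $S$ and $A$ are.

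We set $\kappa_{z,\infty}=1$ and $m_z(\infty)=k+1$, and we often omit the argument $\xi$. If $0<\tau_z<\infty$, then $m_z(\tau_z)=\xi$. Consequently
\begin{equation}\label{basic.eq}
h_z\le\frac{\tau_z}{\xi},\qquad\text{and}\qquad m_z(\tau_z)\le\xi\quad\text{if }\tau_z>0 .
\end{equation}
The next lemma covers both a change of centre and a move of the adversary.

\begin{lem}\label{shift.lem}
Consider two triples $(z,S,A)$ and $(z',S',A')$, and a number $y\ge0$. Assume that $d(z',p')\le d(z,p)+y$ whenever $p$ and $p'$ have the same label. Mark with a prime the quantities attached to the second triple. Then, at every level,
\[
\tau'\le\tau+y,\qquad h'\le h+y .
\]
If $0<\tau'<\infty$, we have more precisely $h'\le h+y/n'(\tau')$.
\end{lem}

\begin{proof}
For $t>0$ and $u=\max(t,d(z,p))$,
\[
\kappa_{z',t+y}(p')\ge\frac{t+y}{u+y}\ge\frac tu=\kappa_{z,t}(p).
\]
Thus $m'(t+y)\ge m(t)$ and $n'(t+y)\ge n(t)$, and in particular $\tau'\le\tau+y$. If $0<\tau'<\infty$, then
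\[
h'\le G'(\tau+y)=\frac{\tau}{n'(\tau+y)}+\frac{y}{n'(\tau+y)}\le h+\frac y{n'(\tau')}\le h+y .
\]
In the remaining cases, either $h'=0$ or $h=h'=\infty$.
\end{proof}

\subsection{Effect of a request on the Green function.}
A superscript $s$ on $n$, $G$ or $h$ means that $S$ is replaced by $S^s$. This replacement does not affect $m$ or $\tau$.

\begin{prop}[Drift of the Green function]\label{green.prop}
Let $a$ be a point which holds no server of $S$. For every $v\in S$ and $0<t<\infty$,
\[
\sum_{s\ne v}\frac{\big(G^s_v(t)-G_v(t)\big)_+}{e_s}\le\Big(1-\frac{m_v(t)}{n_v(t)}\Big)\frac{G_v(t)}{e_v}.
\]
If $t\ge e_v$, the left-hand side is zero.
\end{prop}

\begin{proof}
We omit $v$ and $t$ from the notation. We have $n^s=n-\kappa(s)+\kappa(a)$. If $t\ge e_v$, then $\kappa(a)=1$, so that $n^s\ge n$ and $G^s\le G$.

Suppose that $t<e_v$. Then $\kappa(a)=t/e_v$, and the triangle inequality gives
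\[
n-n^s=\kappa(s)\,\frac{e_v-\max(t,d(v,s))}{e_v}\le\kappa(s)\,\frac{e_s}{e_v}.
\]
Since $G^s-G=G\,(n-n^s)/n^s$ and $n^s\ge n-1>0$,
\[
\frac{(G^s-G)_+}{e_s}\le\frac{G}{e_v}\,\frac{\kappa(s)}{n-1}.
\]
The server $v$ contributes $1$ to $n$, so $\sum_{s\ne v}\kappa(s)=n-1-m$. Summing over $s\ne v$ gives the factor $1-m/(n-1)$, which is at most $1-m/n$.
\end{proof}

\section{The variations of the potential.}\label{potential.sec}

\subsection{Moves of the adversary.}

\begin{prop}\label{lip.prop}
We have $0\le\Phi\le8W$. Moving one point of $A$ by a distance $\delta$ increases $\Phi(S,A)$ by at most $(k+7)\delta$.
\end{prop}

\begin{proof}
The first claim holds since $\xi\ge1$. For the second, keep a bijection which was optimal before the move. By Lemma \ref{shift.lem}, each cap increases by at most $\delta$. So the price of the pair containing the moved point increases by at most $8\delta$, and each of the $k-1$ other prices by at most $\delta$.
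\end{proof}

\subsection{Moves of the algorithm.}

\begin{prop}\label{drift.prop}
If $a\in A$ holds no server of $S$, then
\[
\LL_a\Phi(S,A)\le-\frac1{10\,(k+1)^{48}} .
\]
\end{prop}

The proof rests on Lemmas \ref{rematch.lem}--\ref{two.lem} and is completed in Section \ref{sum.sec}. We fix $S$, $A$ and $a$, and a bijection $s\mapsto b_s$ which is optimal in \eqref{def.Phi}. From now on, $z$ is the server with $b_z=a$. We set
\[
x=d(z,a)=e_z,\qquad \ell_s=d(s,b_s),\qquad y_s=d(z,s),\qquad x_s=d(z,b_s).
\]
The symbols $\kappa_t$, $\nu_t$, $m$, $n$, $G$, $\tau$, $h$ and $h^s$, written without a centre, refer to the centre $z$.

Let $\gamma_s=c_\xi(s,b_s)$ be the price paid by $s$ at level $\xi$. We call $s$ \emph{free} at this level if $8\ell_s/\xi<h_s$, and \emph{capped} otherwise. By \eqref{basic.eq},
\begin{equation}\label{free.eq}
s\text{ is free}\quad\Longrightarrow\quad \tau_s>8\ell_s .
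\end{equation}
Define
\[
\theta_s=\begin{cases}
1&\text{if $s$ is free, or if }\tau_s\ge e_s,\\
m_s(\tau_s)/n_s(\tau_s)&\text{if $s$ is capped and }0<\tau_s<e_s,\\
0&\text{if }\tau_s=0 .
\end{cases}
\]
A capped server $v$ has $\tau_v<\infty$ and $\gamma_v=h_v$. Proposition \ref{green.prop} with $t=\tau_v$ then gives
\begin{equation}\label{ext.eq}
\sum_{s\ne v}\frac{(h_v^s-h_v)_+}{e_s}\le(1-\theta_v)\frac{\gamma_v}{e_v}.
\end{equation}
If $\tau_v=0$, both sides of \eqref{ext.eq} vanish.

When a server $s\neq z$ moves to $a$, we shall match $z$ with $b_s$. The new price of $z$ is then
\[
\gamma^s=\min\Big(\frac{8x_s}{\xi},\ h^s\Big).
\]

\begin{lem}\label{rematch.lem}
We have $\LL_a\Phi\le\E[D]$, where
\[
D=-\frac{\gamma_z}{x}+\sum_{s\ne z}D_s,\qquad D_s=\frac{\gamma^s-\gamma_z-\theta_s\gamma_s}{e_s}.
\]
\end{lem}

\begin{proof}
We bound $\Phi(S^s,A)$ by choosing a bijection. The moved server $s$ is matched with $a$, at price zero. If $s\ne z$, then $z$ is matched with $b_s$. All other pairs are kept. We fix a level, and sum over $s$, with the weights $1/e_s$, the variations of the price paid by each server.

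The server $z$ contributes $-\gamma_z/x+\sum_{s\ne z}(\gamma^s-\gamma_z)/e_s$.

Let $v\ne z$. Its own move contributes $-\gamma_v/e_v$. If $v$ is free, its price stays at most $8\ell_v/\xi=\gamma_v$ when another server moves. If $v$ is capped, its price is at most $h_v^s$ after $s$ has moved, and \eqref{ext.eq} applies. In both cases the total contribution of $v$ is at most $-\theta_v\gamma_v/e_v$.
\end{proof}

\subsection{Size of the losses.}
We first consider the levels at which $z$ is free. At such a level $\gamma_z=8x/\xi$, and $\tau>8x$ by \eqref{free.eq}. The last statement of Proposition \ref{green.prop} shows that $h^s\le h$ for $s\ne z$. This also holds when $\tau=\infty$.

\begin{lem}\label{loss.lem}
Consider a level at which $z$ is free.
\begin{enumerate}
\item If $s$ is capped, then $\tau<\infty$ and $\displaystyle D_s\le2\nu_\tau(s)-\frac{7}{2\xi}\,\kappa_x(s)$.
\item If $s\ne z$ is free, then $\displaystyle D_s\le\frac8\xi\,\kappa_\tau(b_s)$.
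\item We have $\displaystyle\sum_{s\ \mathrm{capped}}\kappa_x(s)\ge n(x)-\frac94\,\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $s$ is capped, $\xi\le k+1$ and $\tau$ is finite. We claim that
\begin{equation}\label{claim.eq}
h-\theta_s\gamma_s\le(x+2e_s)\,\nu_\tau(s).
\end{equation}
Recall that $\nu_\tau(s)=h/\max(\tau,y_s)$, and note that $y_s\le x+e_s$.

If $\tau_s\ge e_s$, then $\theta_s\gamma_s=h_s$. Lemma \ref{shift.lem} gives $h-h_s\le y_s/n(\tau)=y_sh/\tau$. Since also $h-h_s\le h$, we get $h-h_s\le y_s\nu_\tau(s)$, which implies \eqref{claim.eq}.

If $\tau_s<e_s$, the same lemma gives $\max(\tau,y_s)\le\tau_s+y_s\le x+2e_s$. The right-hand side of \eqref{claim.eq} is then at least $h$. This proves the claim.

Now $\gamma^s\le h$ and $\nu_\tau(s)\le1/n(\tau)\le1/\xi$. Hence
\[
D_s\le\frac{(x+2e_s)\nu_\tau(s)-8x/\xi}{e_s}\le2\nu_\tau(s)-\frac{7x}{\xi e_s}.
\]
Finally $e_s\le x+y_s\le2\max(x,y_s)$, so that $x/e_s\ge\kappa_x(s)/2$.

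(2) By \eqref{basic.eq},
\[
\gamma^s\le\frac8\xi\min(x_s,\tau)=\frac8\xi\,\kappa_\tau(b_s)\,x_s\le\frac8\xi\,\kappa_\tau(b_s)\,(x+e_s+\ell_s).
\]
We subtract $\gamma_z+\theta_s\gamma_s=8(x+\ell_s)/\xi$ and use $\kappa_\tau(b_s)\le1$.

(3) Let $s$ be free, possibly equal to $z$. If $\tau<\infty$, then \eqref{free.eq} and Lemma \ref{shift.lem} give $\ell_s\le(\tau+y_s)/8$. Since $x_s\le y_s+\ell_s$, we obtain $\max(\tau,x_s)\le\frac54\max(\tau,y_s)$. Therefore
\[
\kappa_x(s)\le\kappa_\tau(s)\le\tfrac54\,\kappa_\tau(b_s),
\]
which is also true if $\tau=\infty$. The labels $b_s$ are distinct, so the free servers contribute at most $\frac54m(\tau)\le\frac54\xi$ to $n(x)$. We conclude with $m(x)\le m(\tau)\le\xi$.
\end{proof}

\subsection{Size of the gains.}
At any level, and for $s\ne z$, we can write
\begin{equation}\label{split.eq}
D_s=\frac{(\gamma^s-\gamma_z)_+}{e_s}-g_s,\qquad
g_s=\frac{(\gamma_z-\gamma^s)_++\theta_s\gamma_s}{e_s}\ge0 .
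\end{equation}
The next bound on $g_s$ depends on the position of $b_s$ and not on that of $s$.

\begin{lem}\label{gain.lem}
If $s\ne z$ and $x_s\le x$, then
\[
\E[g_s]\ge\frac{\Delta_s}{x+x_s},\qquad\text{where}\quad\Delta_s=\E\Big[\Big(\gamma_z-\frac{8x_s}\xi\Big)_+\Big].
\]
\end{lem}

\begin{proof}
Since $x_s\le x$, we have $c_\xi(z,b_s)=\min(8x_s/\xi,\gamma_z)$. The bijection is optimal, so exchanging the partners of $z$ and $s$ cannot lower the total price. Thus
\[
\Delta_s=\E\big[c_\xi(z,a)-c_\xi(z,b_s)\big]\le\E\big[c_\xi(s,a)-c_\xi(s,b_s)\big].
\]
The last integrand is nonpositive when $s$ is capped. When $s$ is free, it is at most $8(e_s-\ell_s)/\xi$. Moreover $e_s\le\ell_s+x_s+x$. With $\beta=\E[8/\xi\,;\,s\text{ is free}]$, we get $\Delta_s\le(x+x_s)\beta$.

On the other hand, $\E[\theta_s\gamma_s]\ge\ell_s\beta$, and $\E[(\gamma_z-\gamma^s)_+]\ge\Delta_s$ because $\gamma^s\le8x_s/\xi$. Hence
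\[
\E[g_s]\ge\frac{\Delta_s+\ell_s\beta}{e_s}\ge\frac{\Delta_s}{x+x_s}\cdot\frac{x+x_s+\ell_s}{e_s}\ge\frac{\Delta_s}{x+x_s}.\qedhere
\]
\end{proof}

\subsection{Two bounds on the drift.}
The cap $h$ is nondecreasing in $\xi$, while $8x/\xi$ is decreasing. The levels at which $z$ is free therefore form a half-line. Let $\xi_0$ be its infimum. At these levels $\xi\ge m(\tau)\ge m(x)$, and they include all $\xi>k+1$. Thus
\begin{equation}\label{xi0.eq}
m(x)\le\xi_0\le k+1 .
\end{equation}
At every level, define
\begin{equation}\label{Gamma.eq}
\Gamma=\frac{\theta_z\gamma_z}{x}+\sum_{b\in A:\ d(z,b)\le x}\frac{\big(\gamma_z-8\,d(z,b)/\xi\big)_+}{x+d(z,b)}\ \ge0 .
\end{equation}
The term $b=a$ of this sum is zero, since $\gamma_z\le8x/\xi$.

\begin{lem}\label{two.lem}
We have
\begin{align}
\LL_a\Phi&\le\E\Big[18-\frac{7\,n(x)}{2\xi}\,;\ \xi>\xi_0\Big],\label{boundA.eq}\\
\LL_a\Phi&\le\E\Big[2+\frac8\xi\sum_{b\in A:\ d(z,b)>x}\kappa_\tau(b)\,;\ \xi>\xi_0\Big]-\E[\Gamma].\label{boundB.eq}
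\end{align}
\end{lem}

\begin{proof}
Let $I=\{s\ne z:\ x_s\le x\}$. At a level $\xi<\xi_0$ the server $z$ is capped, so $\gamma^s-\gamma_z\le h^s-h$. By \eqref{split.eq} and \eqref{ext.eq},
\begin{equation}\label{low.eq}
D\le-\frac{\theta_z\gamma_z}{x}-\sum_{s\in I}g_s\le0 .
\end{equation}

Now let $\xi>\xi_0$. We sum the bounds of Lemma \ref{loss.lem}, using \eqref{nu.eq} and $\sum_{b\in A}\kappa_\tau(b)\le\xi$. This gives
\[
D\le2+8-\frac7{2\xi}\Big(n(x)-\frac94\,\xi\Big)\le18-\frac{7\,n(x)}{2\xi}.
\]
Together with \eqref{low.eq} and Lemma \ref{rematch.lem}, this proves \eqref{boundA.eq}.

For $\xi>\xi_0$ and $s\in I$, we have $\gamma^s\le8x_s/\xi\le\gamma_z$, so that $D_s=-g_s$. We apply Lemma \ref{loss.lem} only to the other servers $s\ne z$, and drop the negative term in its first bound. Since $\theta_z=1$,
\[
D\le2+\frac8\xi\sum_{b\in A:\ d(z,b)>x}\kappa_\tau(b)-\frac{\theta_z\gamma_z}{x}-\sum_{s\in I}g_s .
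\]
We integrate this bound over $\xi>\xi_0$ and \eqref{low.eq} over $\xi<\xi_0$. Lemma \ref{gain.lem} then yields \eqref{boundB.eq}.
\end{proof}

\section{The summation over levels.}\label{sum.sec}
Let $p_0=\P(\xi>\xi_0)=\xi_0^{-48}$. By \eqref{xi0.eq}, Proposition \ref{drift.prop} will follow from
\begin{equation}\label{goal.eq}
\LL_a\Phi\le-\frac{p_0}{10}.
\end{equation}
We distinguish three cases, according to the tree sizes around $z$.

\subsection{Many servers near the request.}
Suppose that $n(x)\ge6\xi_0$. By \eqref{boundA.eq} and \eqref{level.eq},
\[
\LL_a\Phi\le p_0\Big(18-21\cdot\frac{48}{49}\Big)\le-2p_0 .
\]

\subsection{Slow growth of the tree.}
Suppose that $m(x/10)\ge\frac34\xi_0$. Let $\xi>\xi_0$, and write $u_b=d(z,b)/x$. At this level,
\[
\Gamma=\frac8\xi\Big(1+\sum_{b:\ u_b\le1}\frac{1-u_b}{1+u_b}\Big).
\]
If $u_b\le1$, then $\kappa_\tau(b)=1$ and
\[
\frac{1-u_b}{1+u_b}\ge1-2u_b\ge2\kappa_{x/10}(b)-\frac65\,\kappa_\tau(b).
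\]
Indeed, for $u_b\le1/10$ the right-hand side is $4/5$. For $1/10\le u_b\le1$, the last inequality amounts to $(1-u_b)(10u_b-1)\ge0$.

If $u_b>1$, then $\kappa_{x/10}(b)=\kappa_x(b)/10\le\kappa_\tau(b)/10$, so that
\[
-\kappa_\tau(b)\ge2\kappa_{x/10}(b)-\frac65\,\kappa_\tau(b).
\]
We sum these inequalities over $b\in A$ and add the inequality $1\ge2-\frac65$. Since $m(\tau)\le\xi$, we obtain
\[
2+\frac8\xi\sum_{b:\ u_b>1}\kappa_\tau(b)-\Gamma
\le2-\frac8\xi\Big(2\,m(x/10)-\frac65\,m(\tau)\Big)
\le\frac{58}5-\frac{12\,\xi_0}{\xi}.
\]
At the other levels $\Gamma\ge0$. Hence \eqref{boundB.eq} and \eqref{level.eq} give
\[
\LL_a\Phi\le p_0\Big(\frac{58}5-12\cdot\frac{48}{49}\Big)=-\frac{38}{245}\,p_0\le-\frac{p_0}{10}.
\]

\subsection{Fast growth of the tree.}
Suppose finally that $n(x)<6\xi_0$ and $m(x/10)<\frac34\xi_0$. The first expectation in \eqref{boundB.eq} is at most $10p_0$, so it is enough to prove that $\E[\Gamma]\ge11p_0$. For this we use the larger weight of the levels below $\xi_0$.

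The function $u\mapsto u\,m(u)^{-45}$ is continuous and positive on $(0,x]$, and tends to $0$ at $0$. Let $t\in(0,x]$ be a point where it is maximal, and set
\[
\lambda=\frac{\xi_0}{m(t)},\qquad r=\frac t{48\lambda}.
\]
By \eqref{xi0.eq} we have $\lambda\ge1$, so that $r\le t\le x$. Comparing $t$ with $x/10$ gives
\begin{equation}\label{max.eq}
\frac tx\,\lambda^{45}\ge\frac1{10}\Big(\frac43\Big)^{45}\ge\frac{4.2^9}{10}\ge4\cdot10^4 .
\end{equation}
The choice of $t$ also ensures that $A$ has enough points near $z$, in the following sense.

\begin{lem}\label{count.lem}
We have $\displaystyle r+\sum_{b\in A}\big(r-d(z,b)\big)_+\ge\frac{m(t)\,r^2}{2t}$.
\end{lem}

\begin{proof}
The left-hand side is $\int_0^rN(u)\,du$, where $N(u)=1+\#\{b\in A:\ d(z,b)\le u\}$. We have
\[
m(u)=N(u)+u\sum_{b:\ d(z,b)>u}\frac1{d(z,b)} .
\]
So the continuous function $\varphi(u)=u/m(u)$ has derivative $N(u)/m(u)^2$ outside a finite set, and it tends to $0$ at $0$.

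For $u\le t$, the maximality of $t$ gives $m(u)\ge m(t)(u/t)^{1/45}\ge m(t)(u/t)^{1/3}$. After taking cubes, this reads $m(u)^2\ge m(t)^3\varphi(u)/t$. Hence
\[
\int_0^rN(u)\,du=\int_0^rm(u)^2\varphi'(u)\,du\ge\frac{m(t)^3}{2t}\,\varphi(r)^2 .
\]
We conclude with $\varphi(r)\ge r/m(t)$.
\end{proof}

Consider a level $\xi>m(t)$. Then $\tau\ge t$. Since $n(t)\le n(x)<6\xi_0=6\lambda m(t)$,
\[
h\ge G(t)\ge\frac t{6\lambda\,m(t)}\ge\frac t{6\lambda\xi}=\frac{8r}\xi .
\]
As $r\le x$, it follows that $\gamma_z\ge8r/\xi$.

Next, either $\theta_z=1$, or $t\le\tau<x$ and $\theta_z=m(\tau)/n(\tau)\ge m(t)/n(x)$. In both cases $\theta_z\ge1/(6\lambda)$. The denominators in the sum in \eqref{Gamma.eq} are at most $2x\le6\lambda x$. By Lemma \ref{count.lem},
\[
\Gamma\ge\frac{8}{6\lambda x\,\xi}\Big(r+\sum_{b\in A}\big(r-d(z,b)\big)_+\Big)
\ge\frac{8}{6\lambda x\,\xi}\cdot\frac{m(t)\,t}{2\,(48\lambda)^2}
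=\frac1{3456\,\lambda^3}\cdot\frac tx\cdot\frac{m(t)}\xi .
\]
We integrate over $\xi>m(t)$, using \eqref{level.eq} and $m(t)^{-48}=\lambda^{48}p_0$. With \eqref{max.eq}, this gives
\[
\E[\Gamma]\ge\frac{48}{49\cdot3456}\cdot\frac tx\,\lambda^{45}\,p_0\ge\frac{40000}{3528}\,p_0\ge11p_0 .
\]
Thus \eqref{goal.eq} holds in all three cases, and Proposition \ref{drift.prop} is proved. \qed

\subsection{Proof of Theorem \ref{main.theo}.}
By Propositions \ref{lip.prop} and \ref{drift.prop}, Lemma \ref{potential.lem} applies to $\Phi$ with $M=k+7$ and $1/\varepsilon=10(k+1)^{48}$. It gives
\[
\mathbf E[\mathrm{cost}_{\mathrm{harmonic}}]\le10k(k+1)^{48}\Big((k+7)\,\mathbf E[\mathrm{cost}_{\mathrm{adversary}}]+8\,W(S_0,A_0)\Big).
\]
For every integer $k\ge1$, both $k(k+7)$ and $8k$ are at most $2(k+1)^2$. \qed

\subsection{Discussion on the choice of the parameters.}
The potential has two numerical parameters. The factor $8$ in \eqref{def.c} lets the gain at a level where $z$ is free exceed the loss due to the capped servers. That loss is at most $2$ however many such servers there are, because it is bounded by twice the mass of the local mean $\nu_\tau$. The exponent $48$ is imposed by the case of fast growth. There, a drop of the tree size by a factor $3/4$ has to make up for all the constants lost in the estimates.

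We have not tried to optimize these values. Any constant lost at this step raises the exponent of $k$, so the present argument does not give the order $k^2$. Whether the exact ratio is $k(k+1)/2$ is not decided here.

\end{document}
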